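# An effective Briançon–Skoda theorem for arbitrary singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Briançon–Skoda theorem, in its $L^2$ form, from $\mathbb C^n$ to every reduced complex germ of pure dimension, with an explicit exponent. For a Cohen–Macaulay germ the exponent exceeds the classical one by at most the $\delta$-invariant of any reduced curve section, and this is sharp in every dimension. This addresses Huneke's problem of estimating the uniform Briançon–Skoda exponent by invariants of the ring. We also give an explicit uniform Artin–Rees number, and analogues in positive characteristic.

## 1. Introduction

Let $(X,0)$ be a reduced complex analytic germ of pure dimension $n\ge1$, with local ring $(R,\mathfrak m)$. Throughout, $I=(f_1,\dots,f_m)\subset\mathfrak m$ and $\mu=\min(m,n)$. Say that $X$ has *loss at most $b$* if
$$\overline{I^{\mu+b+l-1}}\subset I^l\qquad\text{for all $I$ and all } l\ge1 .$$

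### Known results

The Briançon–Skoda theorem [BS] says that $\mathbb C^n$ has loss $0$. More precisely, $\phi\in I^l$ whenever $|\phi|^2|f|^{-2(\mu+l-1+\varepsilon)}$ is integrable near $0$ for some $\varepsilon>0$. Sznajdman gave an elementary proof [Sz1, Theorems 1.1 and 1.2]. Lipman and Sathaye [LS] proved $\overline{I^{m+l-1}}\subset I^l$ in every regular ring.

Huneke [Hu] proved that every $X$ has finite loss. Andersson, Samuelsson and Sznajdman [ASS] gave an analytic proof, with a constant depending on auxiliary resolutions. Ma, McDonald, R.G. and Schwede [MMRS] extended Huneke's theorem to all reduced quasi-excellent rings of finite dimension.

The problem of estimating the loss by invariants of $R$ is raised in [Hu, Remark 4.14], [HV, p. 657] and [ASS]. The explicit estimates I know concern special classes:

* Rational singularities have loss $0$ [LT, AH, MMRS]; see also [Li].
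* Du Bois singularities have loss at most $1$ [MMRS].
* Certain isolated singularities are treated in [HV], and plane branches in [Sz2]. For normal surfaces there are bounds by the geometric and arithmetic genus; see [OWY].

For general rings, Diembeck [Di] obtains $(\overline{I^{m+l-1}})^N\subset I^l$ with $N$ a descendability index. The loss in that statement grows with $l$.

### New results

**Theorem A.** *Let $X$ be Cohen–Macaulay. Let $t_1,\dots,t_{n-1}\in\mathfrak m$ be such that $\mathcal O_C=R/(t_1,\dots,t_{n-1})$ is reduced of dimension one, and put $\delta(C)=\dim_{\mathbb C}\overline{\mathcal O_C}/\mathcal O_C$. Then*
$$\overline{I^{\min(m,n)+\delta(C)+l-1}}\subset I^l\qquad\text{for all $I$ and all } l\ge 1.$$
*For all $n\ge m\ge1$, $l\ge1$ and $\delta\ge0$, there is a hypersurface with $\delta(C)=\delta$ for which the exponent cannot be lowered.*

General linear forms $t_i$ give such a curve, and nothing is assumed about the singular locus. For example, $x^2=g(z_1,\dots,z_n)$ has loss at most $\lfloor\frac12\operatorname{ord}g\rfloor$ for every $g\neq0$ vanishing at $0$.

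**Corollary B.** *A reduced pure-dimensional affine variety of degree $D$ has loss at most $\binom D2$ at each Cohen–Macaulay point. For even $D\ge4$, in every dimension, some hypersurface of degree $D$ has loss at least $D^2/4$.*

To state the general theorem, write $k=\mathbb C$. Elements $t_1,\dots,t_d\in\mathfrak m$ define a homomorphism from the power series ring $A=k\{t_1,\dots,t_d\}$ to $R$.

**Definition.** For an $R$-module $M$, let $e_d(M)$ be the least $e\ge0$ for which one can choose $t_1,\dots,t_d\in\mathfrak m$ with the following property: for every $z\in\mathfrak m$ there is a monic $P\in A[Z]$ of degree $e$ with $P(z)M=0$.

This number depends only on $\operatorname{Ann}M$, and it is $0$ exactly when $M=0$. It is at most $h$ if $\mathfrak m^hM=0$. If $M$ is finitely generated, then
$$e_d(M)\le\dim_k M/(t_1,\dots,t_d)M .\tag{1}$$
Indeed, when the right side is finite, $M$ is generated over $A$ by that many elements (Weierstrass finiteness), and Cayley–Hamilton applies. In particular $e_d(M)<\infty$ if $\dim M\le d$.

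Let $\omega$ be the canonical module of $R$. Let $\Omega\subset\omega$ be the Grauert–Riemenschneider submodule, consisting of the germs of square-integrable holomorphic $n$-forms on $X_{\rm reg}$. Define
$$\delta_n=e_{n-1}(\omega/\Omega),\qquad \delta_j=e_{j-1}\big(H^j_{\mathfrak m}(R)\big)\quad(1\le j<n),$$
$$b(X)=\delta_n+\sum_{j=1}^{n-1}j(n-j+1)\,\delta_j .$$
These numbers are finite (§2). If $X$ is Cohen–Macaulay, then $b(X)=\delta_n$. By Kempf's criterion, $b(X)=0$ exactly when the singularity is rational.

For an $n$-form $\eta$ write $|\eta|^2=i^{n^2}\eta\wedge\bar\eta$. Put $dV=\sum|\eta_i|^2$, where the $\eta_i$ generate $\Omega$. Let $\hat I^{(c)}$ consist of those $\phi\in R$ for which
$$\int|\phi|^2|f|^{-2(c+\varepsilon)}\,dV<\infty\tag{2}$$
near $0$, for some $\varepsilon>0$. The integrand is taken to be $0$ where $\phi=0$.

We have $\overline{I^c}\subset\hat I^{(c)}$ for $c\geq 1$. Indeed, on a resolution $dV$ is smooth, and a small negative power of $|f|$ is locally integrable on each component where $f\not\equiv0$ [Sz1, Lemma 2.3].

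**Theorem C.** *For every reduced pure-dimensional germ $X$, every $I$ and every $l\ge1$,*
$$\hat I^{(\min(m,n)+b(X)+l-1)}\subset I^l .$$
*In particular, $X$ has loss at most $b(X)$.*

For $X=\mathbb C^n$ this is exactly [Sz1, Theorem 1.2]. The terms with $j<n$ cannot be omitted (§6), although I do not claim that their coefficients are optimal. Within the special classes listed above, the earlier bounds can be smaller than $b(X)$.

The method also makes the uniform Artin–Rees theorem of [Hu] effective.

**Theorem D.** *Let $M'\subset M$ be finitely generated modules over $R=k\{z_1,\dots,z_n\}$, and put*
$$h=n-1+\sum_{j=0}^{n-1}(j+1)(n-j)\,e_j\big(H^j_{\mathfrak m}(M/M')\big).$$
*Then $h<\infty$, and $I^{l+h}M\cap M'\subset I^lM'$ for all ideals $I$ and all $l\ge1$.*

Applying Theorem D to $\mathcal O_X\subset\bigoplus\mathcal O_{X_i}$, and Theorem C to the irreducible components $X_i$, gives an explicit exponent also for reduced germs of mixed dimension. In §7 we prove Theorem A, Theorem D and the integral closure statement of Theorem C in characteristic $p$.

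**Sources of ideas.** The use of duality and traces goes back to [LS, LT]. Approximating an arbitrary ideal by parameter ideals is an idea of Aberbach and Huneke [AH]. The restriction argument in §6 is Elkik's [El]. Proposition 4 is a quantitative algebraic counterpart of the dimension principle for residue currents used in [ASS]. The new ingredient is the combination of Cayley–Hamilton with Lemma 1, a form of Abhyankar's inequality. It bounds the cost of the singularities independently of $I$.

## 2. Preliminaries

A system of parameters $y_1,\dots,y_n$ makes $R$ a finite torsion-free module over $S=k\{y_1,\dots,y_n\}$. Write $\mathfrak n$ for the maximal ideal of $S$, and $K$ for its fraction field. Then $L=R\otimes_SK$ is a product of finite field extensions of $K$.

We use the standard description of $\omega$ [Ba, HP]. For every choice of $y$, it is the module of meromorphic forms $h\,dy_1\wedge\dots\wedge dy_n$ with $h\in L$ and $\operatorname{Tr}_{L/K}(hR)\subset S$. Sending this form to $\operatorname{Tr}(h\,\cdot)$ identifies $\omega$ with $\operatorname{Hom}_S(R,S)$. The submodule $\Omega$ is the stalk of $\sigma_*\omega_{\tilde X}$ for any resolution $\sigma:\tilde X\to X$. The quotient $\omega/\Omega$ is supported on $X_{\rm sing}$, so $\delta_n<\infty$.

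For a finitely generated $R$-module $M$, local duality gives
$$\operatorname{Ann}_R\operatorname{Ext}_S^q(M,S)=\operatorname{Ann}_RH^{n-q}_{\mathfrak m}(M),\tag{3}$$
and $\dim\operatorname{Ext}^q_S(M,S)\le n-q$. Since $R$ is torsion-free, its projective dimension at a nonzero prime of $S$ is less than the height of that prime. Hence $\operatorname{Ext}_S^n(R,S)=0$, and $\dim\operatorname{Ext}^q_S(R,S)\le n-q-1$ for $q\ge1$. So every $\delta_j$ is finite.

**Lemma 1.** *Let $A=k\{t_1,\dots,t_d\}\to F$ be a $k$-algebra homomorphism to a field. Let $v$ be a discrete valuation of $F$ that is nonnegative on $A$ and positive on its maximal ideal $\mathfrak m_A$. Suppose the initial forms of $z_1,\dots,z_{d+1}\in F^*$ in $\operatorname{gr}_vF$ are algebraically independent over $k$. If $P_1,\dots,P_{d+1}\in A[Z]$ are monic of degree $e$, then*
$$v(P_i(z_i))\le e\,v(z_i)\quad\text{for some } i.$$

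*Proof.* Normalize $v$ to be integer-valued. Let $G\subset\operatorname{gr}_vF$ be the graded algebra spanned by the initial forms of elements of $A$. Then
$$\sum_{j<r}\dim_kG_j\le\dim_kA/\mathfrak m_A^r=O(r^d).$$
So $G$ does not contain $d+1$ algebraically independent homogeneous elements, and $\operatorname{trdeg}_kG\le d$. The initial form of some $z_i$ is therefore transcendental over $G$. For this $i$, the terms of least value in $P_i(z_i)=\sum a_jz_i^j$ cannot cancel. Thus $v(P_i(z_i))=\min_jv(a_jz_i^j)\le v(z_i^e)$. ∎

**Lemma 2.** *Let $\mathfrak q$ be $\mathfrak m$-primary and $N\ge1$. There is a system of parameters $y_1,\dots,y_n\in I+\mathfrak q$ such that*
$$I\subset\overline{(y_1,\dots,y_\mu,\;y_{\mu+1}^N,\dots,y_n^N)} .$$

*Proof.* Let $\mathfrak q=(x_1,\dots,x_r)$ and $\mathfrak b=I+\mathfrak q^N$. The fibre ring $F=\bigoplus\mathfrak b^i/\mathfrak m\mathfrak b^i$ has dimension $n$. Write $[x]\in F_1$ for the class of $x\in\mathfrak b$.

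The ideal $I+(x_1^N,\dots,x_r^N)$ is a reduction of $\mathfrak b$, so $\dim F/([x_1^N],\dots,[x_r^N])\le m$. Hence a prime $\mathfrak p$ with $\dim F/\mathfrak p>m$ misses some $[x_i^N]$. For such a prime, the condition $[(\sum\lambda_ix_i)^N]\notin\mathfrak p$ defines a nonempty Zariski open set of $\lambda\in k^r$.

Avoiding finitely many primes at each step, we can therefore choose $y_n,\dots,y_{\mu+1}\in\mathfrak q$ with
$$\dim F/([y_{\mu+1}^N],\dots,[y_n^N])\le\mu .$$
There is nothing to choose if $\mu=n$. Now choose $y_1,\dots,y_\mu\in\mathfrak b$ whose classes cut the dimension to zero. Then $(y_1,\dots,y_\mu,y_{\mu+1}^N,\dots,y_n^N)$ is a reduction of $\mathfrak b$. ∎

## 3. The trace estimate

**Proposition 3.** *Let $l'\ge1$, and let $\phi$ satisfy (2) with $c=\mu+\delta_n+l'-1$. Fix an integer $N>n/\varepsilon$. For any $\mathfrak m$-primary $\mathfrak q$, choose $y$ as in Lemma 2. Then $\psi(\phi)\in\mathfrak n^{l'}$ for every $\psi\in\operatorname{Hom}_S(R,S)$.*

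*Proof.* **Step 1: valuations.** Give $y_i$ the weight $\rho_i=N$ for $i\le\mu$, and $\rho_i=1$ for $i>\mu$. The total weight is $|\rho|=N\mu+n-\mu$. Let $w$ be the corresponding monomial valuation of $K$. Let $\mathcal V$ be the finite set of all extensions of $w$ to the field factors of $L$, viewed as functions on $L$. Put $\nu=\min_{v\in\mathcal V}v$.

Each $v\in\mathcal V$ is discrete, nonnegative on $R$ and positive on $\mathfrak m$. By Lemma 2,
$$\nu(f_i)\ge N\quad\text{for all } i.\tag{4}$$

Choose $A=k\{t_1,\dots,t_{n-1}\}$ realizing $\delta_n$, and monic $P_i\in A[Z]$ of degree $\delta_n$ with $P_i(y_i)\,\omega\subset\Omega$. Each $v\in\mathcal V$ extends a monomial valuation, so the initial forms of $y_1,\dots,y_n$ are algebraically independent. By Lemma 1, $v(P_i(y_i))\le N\delta_n$ for some $i$ depending on $v$. A general $k$-linear combination $a$ of the $P_i(y_i)$ thus satisfies
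$$a\,\omega\subset\Omega,\qquad a\in L^*,\qquad \nu(1/a)\ge-N\delta_n .\tag{5}$$

**Step 2: the estimate.** Put $g=\psi(\phi)$, which we may assume is nonzero. We claim that
$$w(g)+|\rho|\ge N(c+\varepsilon-\delta_n).\tag{6}$$

For a closed ball $\Theta\subset\mathbb C^n$ and small $s>0$, let
$$\Theta_s=\{(s^{\rho_1}\theta_1,\dots,s^{\rho_n}\theta_n):\theta\in\Theta\},\qquad U_s=\pi^{-1}(\Theta_s),$$
where $\pi=(y_1,\dots,y_n):X\to\mathbb C^n$ is a branched covering with $\pi^{-1}(0)=\{0\}$. Then $\operatorname{vol}\Theta_s\asymp s^{2|\rho|}$, and $U_s$ shrinks to $0$ as $s\to0$. All implied constants are independent of $s$.

Given finitely many $G\in K^*$, we can choose $\Theta$ to avoid the zeros of the weighted initial forms of their numerators and denominators. Then $|G|\asymp s^{w(G)}$ on $\Theta_s$.

For $z\in L$, the characteristic polynomial $Z^r+c_1Z^{r-1}+\dots+c_r$ of $z$ over $K$ satisfies $w(c_i)\ge i\,\nu(z)$. Its roots at a general point are the values of $z$ on the fibre of $\pi$, and they are bounded by $2\max|c_i|^{1/i}$. So for suitable $\Theta$ we have $|z|\lesssim s^{\nu(z)}$ almost everywhere on $U_s$.

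By (4) and (5), we can therefore choose $\Theta$ so that
$$|g|\asymp s^{w(g)}\ \text{ on }\Theta_s,\qquad |f|\lesssim s^N\ \text{ and }\ |a|^{-1}\lesssim s^{-N\delta_n}\ \text{ a.e. on }U_s .$$

View $\psi$ as a form $h\,dy$, so that $g(y)=\sum_{\pi(x)=y}\phi(x)h(x)$ for general $y$. Since $a\psi\in\Omega$, we have $|a\psi|^2\lesssim dV$. Cauchy–Schwarz on the fibres gives
$$
s^{2w(g)+2|\rho|}\asymp\int_{\Theta_s}|g|^2|dy|^2
\lesssim\int_{U_s}|\phi|^2|a|^{-2}|a\psi|^2
\lesssim s^{2N(c+\varepsilon-\delta_n)}\int_{U_s}\frac{|\phi|^2\,dV}{|f|^{2(c+\varepsilon)}} .
$$
The last integral is bounded by (2). Letting $s\to0$ proves (6).

**Step 3: conclusion.** By (6),
$$w(g)\ge N(l'-1)+N\varepsilon-(n-\mu)>N(l'-1).$$
All weights are at most $N$, so every monomial of $g$ has degree at least $l'$. ∎

If $X$ is Cohen–Macaulay, this already proves Theorem C. In that case $R$ is free over $S$, so Proposition 3 with $l'=l$ gives $\phi\in\mathfrak n^lR\subset I^l+\mathfrak q$. Since $\mathfrak q$ is arbitrary, Krull's intersection theorem gives $\phi\in I^l$.

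## 4. An effective dimension principle

Let $y$ be any system of parameters of $R$. The injective hull $E=H^n_{\mathfrak n}(S)$ of $k$ has basis $y^{-\alpha}$, $\alpha\in\mathbb Z_{>0}^n$. Its submodule $E_l=(0:_E\mathfrak n^l)$ is spanned by the $y^{-\alpha}$ with $|\alpha|\le n+l-1$.

**Proposition 4.** *Let $M$ be a finitely generated $R$-module and $0\le q\le n-1$. Put $d=n-q-1$, and assume $e=e_d(M)<\infty$. Then for every $l\ge1$ the natural map*
$$\operatorname{Tor}^S_q(M,E_l)\longrightarrow\operatorname{Tor}^S_q\big(M,E_{l+(q+1)(n-q)e}\big)$$
*is zero.*

*Proof.* Assume $M\ne0$ and put $\beta=(d+1)e$. Consider the rings
$$\mathcal S=S[u,T_1,\dots,T_n]/(y_i-uT_i)_{i},\qquad \mathcal B=(R/\operatorname{Ann}M)\otimes_S\mathcal S,$$
graded by $\deg T_i=1$ and $\deg u=-1$. Note that $\mathcal B/(\mathfrak m,u)=k[T]$.

**Step 1.** *If $\mathfrak p\supset(\mathfrak m,u)$ is a prime of $\mathcal B$ with $\dim\mathcal B/\mathfrak p>d$, then $u^\beta=0$ in $\mathcal B_{\mathfrak p}$.*

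After renumbering, $T_1,\dots,T_{d+1}$ are algebraically independent over $k$ modulo $\mathfrak p$. Choose $A=k\{t_1,\dots,t_d\}$ realizing $e$, and monic $P_i\in A[Z]$ of degree $e$ with $P_i(y_i)M=0$. The regular local ring
$$W=A[u,T_1,\dots,T_{d+1}]_{(\mathfrak m_A,u)}$$
maps to $\mathcal B_{\mathfrak p}$. This map kills the ideal $\mathfrak g=(P_1(uT_1),\dots,P_{d+1}(uT_{d+1}))$.

Let $v$ be a discrete valuation of $\operatorname{Frac}W$ dominating $W$. Its residue field contains $k(T_1,\dots,T_{d+1})$, so the initial forms of the $uT_i$ are algebraically independent over $k$. Lemma 1 gives $v(\mathfrak g)\le v(u^e)$. By the valuative criterion [HS, §6.8], $u^e\in\overline{\mathfrak g}$. Since $W$ is regular, [LS] gives $u^\beta\in\overline{\mathfrak g^{d+1}}\subset\mathfrak g$. This proves Step 1.

**Step 2.** *For every $\mathcal B$-module $H$ and every $j>d$, we have $u^\beta H^j_{(T)}(H)=0$.*

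Let $\mathcal B'=\mathcal B/(0:u^\beta)$. By Step 1, $\dim\mathcal B'/(\mathfrak m,u)\le d$. So there are $k$-linear forms $\ell_1,\dots,\ell_d$ in $T$ such that, for large $r$,
$$\mathcal B'_r=\sum_i\ell_i\mathcal B'_{r-1}+\mathfrak m\mathcal B'_r+u\mathcal B'_{r+1}.$$
The $R$-module $\mathcal B'_r$ is generated by the monomials of degree $r$ in $T$. Also $u\mathcal B'_{r+1}\subset\mathfrak m\mathcal B'_r$, because $uT_i=y_i$. By Nakayama's lemma, $(T)^r\subset(\ell_1,\dots,\ell_d)$ in $\mathcal B'$.

Thus $H^j_{(T)}$ vanishes on $\mathcal B'$-modules for $j>d$. Multiplication by $u^\beta$ on $H$ factors through the $\mathcal B'$-module $u^\beta H$. This proves Step 2.

**Step 3.** The ring $\mathcal S$ is obtained from $k[u,T]$ by the flat base change $k[y]\to S$. Hence $H^j_{(T)}(\mathcal S)=0$ for $j\ne n$. Since $H^n_{(T)}(k[u,T])$ is $(y)$-power torsion, it is unchanged by this base change. So $\mathcal E=H^n_{(T)}(\mathcal S)$ has $k$-basis $u^iT^{-\alpha}$, with $i\ge0$ and $\alpha\in\mathbb Z^n_{>0}$.

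The rule $u^iT^{-\alpha}\mapsto y^{-\alpha}$ identifies the degree $-(n+l-1)$ part of $\mathcal E$ with the $S$-module $E_l$. Multiplication by $u$ becomes the inclusion $E_l\subset E_{l+1}$. It therefore suffices to show that $u^{(q+1)\beta}$ kills $\operatorname{Tor}_q^S(M,\mathcal E)$.

Tensor a finite free $S$-resolution of $M$ with the Čech complex of $T_1,\dots,T_n$ on $\mathcal S$. This gives a spectral sequence of $\mathcal S$-modules
$$H^j_{(T)}\big(\operatorname{Tor}^S_i(M,\mathcal S)\big)\ \Longrightarrow\ \operatorname{Tor}^S_{n+i-j}(M,\mathcal E).$$
The terms contributing to $\operatorname{Tor}_q$ have $j=n-q+i$ with $0\le i\le q$. There are $q+1$ of them, and each has $j>d$. Each $\operatorname{Tor}^S_i(M,\mathcal S)$ is a $\mathcal B$-module, so by Step 2 each term is killed by $u^\beta$. ∎

## 5. Proofs of Theorems C and D

For a finitely generated $R$-module $M$, let $D^\bullet$ be the $S$-dual of a finite free $S$-resolution of $M$. Then $\operatorname{Ext}^i_S(M,E_l)=H^i(D^\bullet\otimes_S E_l)$. The truncations $\tau_{\le i+q}D^\bullet$ define a finite filtration
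$$0=G_{-1}\subset G_0\subset G_1\subset\cdots$$
of this module. The quotient $G_q/G_{q-1}$ is a subquotient of
$$\operatorname{Tor}_q^S\big(\operatorname{Ext}^{i+q}_S(M,S),E_l\big),\tag{7}$$
and all of this is natural in $E_l$. So if $E_l\subset E_{l'}$ induces zero on (7), it sends $G_q$ into $G_{q-1}$. For $i=0$, the submodule $G_0$ is the image of $\operatorname{Hom}_S(M,S)\otimes E_l$.

**Proof of Theorem C.** Let $\phi\in\hat I^{(\mu+b(X)+l-1)}$, and put $l'=l+\sum_{j<n}j(n-j+1)\delta_j$. Given an $\mathfrak m$-primary $\mathfrak q$, Proposition 3 provides parameters $y_i\in I+\mathfrak q$ with $\psi(\phi)\in\mathfrak n^{l'}$ for all $\psi\in\operatorname{Hom}_S(R,S)$.

Let $\lambda\in\operatorname{Hom}_S(R,E_l)$. Use the filtration above with $M=R$ and $i=0$. Since $\operatorname{Ext}^n_S(R,S)=0$, we have $\lambda\in G_{n-1}$. For $q=n-j\ge1$, Proposition 4 and (3) show that raising $l$ by $j(n-j+1)\delta_j$ sends $G_q$ into $G_{q-1}$.

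Consequently, as a map to $E_{l'}$, the functional $\lambda$ lies in $G_0$. That is, $\lambda=\sum\psi_i(\cdot)\,\xi_i$ with $\psi_i\in\operatorname{Hom}_S(R,S)$ and $\xi_i\in E_{l'}$. Hence $\lambda(\phi)=0$.

As $\lambda$ is arbitrary, Matlis duality gives $\phi\in\mathfrak n^lR\subset I^l+\mathfrak q$. As $\mathfrak q$ is arbitrary, $\phi\in I^l$. ∎

**Proof of Theorem D.** Finiteness of $h$ follows from (1), (3) and the dimension bound after (3). Put $l'=l+h-(n-1)$.

Suppose first that $I$ is $\mathfrak m$-primary, and let $J=(y_1,\dots,y_n)$ be a reduction of $I$. Since $R$ is regular, $I^{l+h}\subset J^{l'}$. Use the filtration for the module $M/M'$ with $i=1$. Proposition 4 and (3), applied with $q=n-1-j$ for $0\le j<n$, show that
$$\operatorname{Ext}^1_S(M/M',E_l)\to\operatorname{Ext}^1_S(M/M',E_{l'})$$
is zero. By Matlis duality, so is
$$\operatorname{Tor}_1^S(M/M',S/\mathfrak n^{l'})\to\operatorname{Tor}_1^S(M/M',S/\mathfrak n^{l}).$$
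The connecting homomorphism maps the left side onto $(J^{l'}M\cap M')/J^{l'}M'$. By naturality, $J^{l'}M\cap M'\subset J^lM'$, as required.

For general $I$, apply this to $I+\mathfrak m^r$ for all $r$ and use Krull's intersection theorem. ∎

**Remark (logarithmic forms).** Let $g_0\in R$ be a nonzerodivisor vanishing on $X_{\rm sing}$. Let $\Omega'$ consist of those $\eta\in\omega$ for which $|g_0|^\gamma|\eta|^2$ is integrable near $0$ for every $\gamma>0$. In the bound for the loss, one may replace $\delta_n$ by $1+e_{n-1}(\omega/\Omega')$.

To see this, run Proposition 3 with $\Omega'$ in place of $\Omega$, assuming $|\phi|\lesssim|f|^{c+1}$. For suitable $\Theta$ we have $|g_0|\gtrsim s^B$ on $U_s$ for some $B$. So $\int_{U_s}|a\psi|^2\lesssim s^{-B\gamma}$ for every $\gamma>0$. This gives (6) with $\varepsilon=1$, and the rest is unchanged.

Normal Cohen–Macaulay Du Bois singularities have $\Omega'=\omega$ [KSS], so for them we recover the bound of [MMRS].

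## 6. Curve sections and sharpness

**Proof of Theorem A.** Write $Q_X=\omega/\Omega$. By Theorem C and (1), the containment follows from
$$\dim_k Q_X/(t_1,\dots,t_{n-1})Q_X\le\delta(C).\tag{8}$$

The $t_i$ form a regular sequence. A local ring is reduced if its quotient by a nonzerodivisor in the maximal ideal is reduced. So each $R/(t_1,\dots,t_i)$ is reduced and Cohen–Macaulay. For the curve itself, duality gives $\dim_kQ_C=\delta(C)$. By induction, it suffices to show that if $H=\{t=0\}$ is a reduced Cartier divisor on $X$, then $Q_X/tQ_X$ is a quotient of $Q_H$.

Adjunction identifies $\omega_X/t\omega_X$ with $\omega_H$, by $\eta\mapsto\operatorname{Res}_H(\eta/t)$. We must show that the image of $\Omega_X$ contains $\Omega_H$.

The space $X$ is smooth at the general points of $H$. Choose a projective resolution $\sigma:\tilde X\to X$ that is an isomorphism there, and such that the strict transform $\tilde H$ is smooth. Consider
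$$0\to\omega_{\tilde X}\to\omega_{\tilde X}(\tilde H)\to\omega_{\tilde H}\to0 .$$
Grauert–Riemenschneider vanishing says that $R^1\sigma_*\omega_{\tilde X}=0$; see [Ta] for analytic spaces. So every $\xi\in\Omega_H$ is the residue of a germ $\zeta$ of $\sigma_*\omega_{\tilde X}(\tilde H)$. The form $t\zeta$ is holomorphic on $\tilde X$. Thus it lies in $\Omega_X$, and it maps to $\xi$. This proves (8), and with it the $L^2$ form of Theorem A as well.

*Sharpness.* Let $X=\{x^2=y^{2\delta+1}\}\times\mathbb C^{n-1}$, with coordinates $z_2,\dots,z_n$ on the second factor. The section $z=0$ has $\delta$-invariant $\delta$. Put $N=2m$ and
$$I=(y,z_2^N,\dots,z_m^N),\qquad\phi=x\,y^{l-1}(z_2\cdots z_m)^{N-1}.$$
Then $\phi^N\in I^{N\gamma}$, where
$$\gamma=\delta+\tfrac12+l-1+(m-1)\big(1-\tfrac1N\big)\ge m+\delta+l-2 .$$
So $\phi\in\overline{I^{m+\delta+l-2}}$. On the other hand, $R$ is free over $k\{y,z\}$ with basis $1,x$. The monomial $y^{l-1}(z_2\cdots z_m)^{N-1}$ does not lie in $(y,z_2^N,\dots,z_m^N)^l$. Hence $\phi\notin I^l$. ∎

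**Proof of Corollary B.** Cut by a general linear space of codimension $n-1$ through the point. By Bertini's theorem the section is a generically reduced curve. It is Cohen–Macaulay at the point, hence reduced there.

A general projection maps the reduced curve birationally onto a reduced plane curve of degree at most $D$, and does not decrease $\delta$. The plane curve has at most $D$ components, so the genus formula gives
$$\delta\le\binom{D-1}2+D-1=\binom D2 .$$
Now apply Theorem A.

For the lower bound, let $D=2r$ with $r\ge2$, and take $X=\{s^2=(s+x^r)^{2r}\}\times\mathbb C^{n-1}$. In the coordinates $x$ and $y=s+x^r$ its equation is $(y-x^r)^2=y^{2r}$, of degree $D$. Near $0$ we have $|s|\lesssim|x|^{r^2}$ on $X$, so $s\in\overline{(x)^{r^2}}$. But $s\notin(x)$, because $R/(x)=k\{s,z\}/(s^2)$. The loss is therefore at least $r^2=D^2/4$. ∎

**The lower terms of $b(X)$ are needed.** Let $R=k\{x,y^2,y^3,x^ry\}\subset k\{x,y\}$. The quotient $k\{x,y\}/R\cong H^1_{\mathfrak m}(R)$ has basis $x^iy$ for $0\le i<r$. So $\delta_2=0$ and $\delta_1=r$. Since $x^ry\in\overline{(x)^r}\setminus(x)$, the loss is at least $r$. Theorem C bounds it by $2r$.

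## 7. Positive characteristic

Now let $k$ be algebraically closed of characteristic $p>0$, and let $k\{z\}$ mean formal power series. Let $R$ be a reduced equidimensional quotient of such a ring, of dimension $n\ge1$.

Let $\kappa:\omega\to\omega$ be dual to the Frobenius action on $H^n_{\mathfrak m}(R)$. Take for $\Omega$ the parameter test module [Sm, ST]. It is the smallest $\kappa$-stable submodule of $\omega$ that agrees with $\omega$ at all minimal primes. The quotient $\omega/\Omega$ is Matlis dual to the tight closure $0^*$ of zero in $H^n_{\mathfrak m}(R)$. Define $b(R)$ by the same formula as $b(X)$.

**Theorem E.** *We have $\overline{I^{\mu+b(R)+l-1}}\subset I^l$ for all $I$ and $l\geq 1$. If $R$ is Cohen–Macaulay and $C$ is a reduced curve section as in Theorem A, then $b(R)\le\delta(C)$. Theorem D holds unchanged.*

*Proof.* Lemmas 1 and 2, Steps 1 and 3 of Proposition 3, Proposition 4, and the proofs of Theorems C and D do not use the characteristic. It remains to prove (8), and to prove (6) for $\phi\in\overline{I^c}$ with some $\varepsilon>0$ depending only on $R$ and $I$.

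*Proof of (6).* Let $\mathcal P$ be the set of minimal primes not containing $I$. We may assume it is nonempty, since otherwise $I=0$. By prime avoidance, choose a nonzerodivisor $g_0\in I+\bigcap_{P\in\mathcal P}P$. By the minimality of $\Omega$, and since $\omega$ is Noetherian, there is an $i_0$ with
$$\Omega=\sum_{i=1}^{i_0}\kappa^i(g_0\Omega).\tag{9}$$
Set $\varepsilon=p^{-i_0}$. Only now choose $N$, $\mathfrak q$ and $y$.

Identify $\omega$ with $\operatorname{Hom}_S(R,S)\subset\operatorname{Hom}_K(L,K)$. Then $(\kappa\eta)(z)=\kappa_S(\eta(z^p))$. Here $\kappa_S$ is the $p^{-1}$-linear map that sends $y^{\alpha-\mathbf 1}$ to $y^{\alpha/p-\mathbf 1}$ if $p$ divides $\alpha$, and to $0$ otherwise, where $\mathbf 1=(1,\dots,1)$. Checking on monomials and then clearing $p$-th power denominators gives
$$w(\kappa_S(G))+|\rho|\ge\big(w(G)+|\rho|\big)/p\qquad(G\in K).\tag{10}$$

Let $L'\subset L$ be the product of the factors corresponding to $\mathcal P$. Then $\phi\in L'$. By (4), $\nu(g_0z)\ge N+\nu(z)$ for $z\in L'$. Define
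$$\alpha_0=\inf\{\,w(\eta(z))+|\rho|-\nu(z):\ \eta\in\Omega,\ 0\ne z\in L'\,\}.$$

This infimum is finite. Indeed, the valuation ring $V$ of $w$ is essentially of finite type over $S$, hence excellent. So its integral closure $\{\nu\ge0\}$ in $L$ is a finite $V$-module. After scaling $z$ so that $0\le\nu(z)<N$, all the values $\eta(z)$ lie in one finitely generated $V$-submodule of $K$.

By (10), for $\eta\in\Omega$ and $0\neq z\in L'$,
$$w\big(\kappa^i(g_0\eta)(z)\big)+|\rho|\ \ge\ p^{-i}\Big(w\big(\eta(g_0z^{p^i})\big)+|\rho|\Big)\ \ge\ p^{-i}(\alpha_0+N)+\nu(z).$$
By (9), $\alpha_0\ge p^{-i}(\alpha_0+N)$ for some $1\le i\le i_0$. Hence $\alpha_0\ge N\varepsilon$. Finally, $\psi(\phi)=(a\psi)(\phi/a)$, where $a\psi\in\Omega$ and $\nu(\phi/a)\ge N(c-\delta_n)$ by (4) and (5). This proves (6).

*Proof of (8).* The Matlis dual of $(\omega/\Omega)\otimes R/(t)$ is the part of $0^*$ killed by $(t)$. Since $R$ is Cohen–Macaulay, the submodule of $H^n_{\mathfrak m}(R)$ killed by $(t)$ is $\operatorname{Frac}(\mathcal O_C)/\mathcal O_C$. The class of $z/x$ lies in $0^*$ exactly when $z\in(t,x)^*$.

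The ring $R$ is regular at the minimal primes of $(t)$. By [HH], it has a test element $\gamma$ outside these primes. If $z\in(t,x)^*$, then $\gamma\,(z/x)^{p^i}\in\mathcal O_C$ for all $i$. So $z/x$ is integral over $\mathcal O_C$. The part of $0^*$ killed by $(t)$ thus embeds in $\overline{\mathcal O_C}/\mathcal O_C$, which has length $\delta(C)$. ∎
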